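# Subordination and the eigenvalue count for the sum of two random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a bounded factor, the exponential moments of the number of eigenvalues of $A+UBU^*$ below a given level. They depend on a single quantity built from the subordination functions. The estimate is uniform in the dimension, in the level and in the two spectra, on which nothing is assumed. It holds for orthogonal, unitary and symplectic $U$, and for the $\beta$-addition of spectra at every $\beta>0$. Consequently, the mean count is within $O(1)$ of the free prediction, and there is a necessary and sufficient condition for Gaussian fluctuations. In the matrix cases we also obtain a local law whose leading constant is that of the Gaussian ensembles.

## 1. Introduction

### 1.1. Subordination

Let $A$ and $B$ be diagonal matrices with spectra $a,b\in\mathbb R^N$. Let $U$ be Haar distributed on the orthogonal, unitary or symplectic group; these cases are labelled $\beta=1,2,4$. We write $\mathcal N(x)$ for the number of eigenvalues of $H=A+UBU^*$ below $x$.

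Let $\mu_a,\mu_b$ be the empirical measures of $a,b$, and let $F$ be the distribution function of their free convolution $\mu_a\boxplus\mu_b$. By Voiculescu's theorem [25], $\mathcal N(x)$ is close to $NF(x)$ to leading order. Our subject is the difference between them.

Put $m_a(z)=\int(y-z)^{-1}\mu_a(dy)$, and define $m_b$ likewise. For $z$ in the upper half-plane $\mathbb C^+$, the Stieltjes transform of $\mu_a\boxplus\mu_b$ is the common value in the subordination system [5]
$$
m_a(\omega_1)=m_b(\omega_2)=\frac1{z-\omega_1-\omega_2},\qquad \omega_1,\omega_2\in\mathbb C^+ .\tag{1}
$$

Kargin [19] showed that the resolvent of $H$ satisfies these equations approximately. He deduced a local law on windows of length about $N^{-1/7}$, at points that he called smooth. These are the real $z=x$ at which $\omega_1,\omega_2$ stay off the real axis and the Jacobian of (1) does not vanish.

We combine the two conditions into one number. If (1) has a solution at $z=x$, set
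$$
R(x)=4N\operatorname{Im}\omega_1\operatorname{Im}\omega_2\,
\Big|m_a'(\omega_1)+m_b'(\omega_2)-(\omega_1+\omega_2-x)^2m_a'(\omega_1)m_b'(\omega_2)\Big|.\tag{2}
$$
Otherwise set $R(x)=0$. Section 3 shows that $R$ is well defined and that $R\le 2N$.

### 1.2. Addition at general $\beta$

Let $k=\beta/2>0$, and let $J(a,\xi)$ be the multivariate Bessel function of type A with parameter $k$. Following Gorin and Marcus [16], the *$\beta$-sum* $c$ of $a$ and $b$ is defined by
$$
\mathbb E\,J(c,\xi)=J(a,\xi)J(b,\xi).
$$
This defines $\mathbb E$ as a linear functional on symmetric polynomials in $c$. For $\beta=1,2,4$, it is the expectation over the spectrum of $H$. That the functional is positive for all $\beta$ is a well-known conjecture, related to Stanley's conjecture on Jack polynomials; see [16]. We neither prove nor assume it.

For a single level $x\notin\{a_i+b_j\}$ the conjecture is not needed. By Proposition 2.1 below, there is exactly one law of a bounded pair $(\mathcal N,\Delta)\in\mathbb Z\times(0,\infty)$ such that
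$$
\lim_{\eta\downarrow0}\mathbb E\prod_{i}(c_i-x-i\eta)^r=\mathbb E\big[\Delta^re^{-i\pi r\mathcal N}\big]\qquad(r>0).\tag{3}
$$
The left side is defined by expansion at infinity and analytic continuation. Whenever the $\beta$-sum is a probability measure, $\mathcal N$ is distributed as the number of $c_i$ below $x$, and $\Delta$ as $\prod|c_i-x|$. We take (3) as the definition of $\mathcal N(x)$ for every $\beta$.

### 1.3. Fluctuations of the eigenvalue count

**Theorem 1.1.** *For all $\beta,S>0$ there is a constant $C=C(\beta,S)$ with the following property. For all $N$, all $a,b\in\mathbb R^N$, all $x\notin\{a_i+b_j\}$ and all $s\in[-S,S]$,*
$$
\left|\log\mathbb E\,e^{s(\mathcal N(x)-NF(x))}-\frac{s^2}{2\pi^2\beta}\log\big(1+R(x)\big)\right|\le C|s| .
$$

The spectra need not be bounded or convergent, and they may have atoms, outliers and any number of scales. At a smooth point, $R$ is of order $N$. With the usual behaviour of $\omega_1,\omega_2$, it is of order $N\kappa^{3/2}$ at distance $\kappa$ inside a square-root edge, and of order $N\kappa^{4/3}$ near a cusp. The theorem covers these regimes and all transitions between them.

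**Corollary 1.2.** *Fix $\beta>0$, and let $a$, $b$ and $x\notin\{a_i+b_j\}$ depend on $N$ in any way.*

*(i) $|\mathbb E\mathcal N(x)-NF(x)|\le C(\beta)$.*

*(ii) If $R(x)\to\infty$, then*
$$
\frac{\pi\sqrt\beta\,\big(\mathcal N(x)-NF(x)\big)}{\sqrt{\log R(x)}}
$$
*converges to a standard Gaussian variable, with all moments.*

*(iii) If $R(x)$ stays bounded, then so does every exponential moment of $\mathcal N(x)-NF(x)$.*

Thus the fluctuations are asymptotically Gaussian exactly when $R\to\infty$. Gaussian fluctuations with logarithmic variance are known for the GUE [17], for the circular and Jacobi $\beta$-ensembles [21], and for one-cut $\beta$-ensembles [9]. For $H$, a mesoscopic central limit theorem in the regular bulk is proved in [4]. For $\beta$-sums, global fluctuations are studied in [26] and edge statistics of Gaussian and Laguerre summands in [20].

### 1.4. Local limit for the eigenvalue distribution

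**Corollary 1.3.** *Let $\beta\in\{1,2,4\}$. For all $N$, $A$, $B$ and $r\ge0$,*
$$
\mathbb P\Big\{\sup_x|\mathcal N(x)-NF(x)|>\frac1\pi\sqrt{\frac2\beta}\,\log N+r\Big\}\le Ce^{-\pi\sqrt{2\beta}\,r}.
$$
*Here $C$ is absolute, and the supremum is over $x\notin\{a_i+b_j\}$.*

The local law therefore holds simultaneously on all intervals whose free mass is much larger than $N^{-1}\log N$. The coefficient of $\log N$ is the one known to be exact for the Gaussian ensembles [13, 8]. To leading order, no choice of $A$ and $B$ gives a less rigid spectrum than they have.

After [19], Bao, Erdős and Schnelli reached the scale $N^{-1+\epsilon}$ in the regular bulk, with counting error $N^\epsilon$ [2], and later treated regular edges [3]. Che and Landon [12] proved bulk universality. These works assume that the limiting measures are regular. For arbitrary spectra, Chatterjee [11] bounded the fluctuations of $\mathcal N(x)$ by $\sqrt N$, up to logarithms.

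### 1.5. Brief overview

We remove the eigenvalues of $B$ one at a time. Each removal acts on the characteristic polynomial of $A$ as a random polar derivative. This is a Möbius transform of the Dixon–Anderson step [1]; related operations on polynomials are studied in [14, 23].

We follow the logarithm of the polynomial along a moving subordination point. This is the method of characteristics, as used for Dyson Brownian motion in [18]. Writing a log-determinant as a sum of martingale increments goes back to [7, 21].

The main difficulty is uniformity, because the Jacobian of (1) may be arbitrarily small. Then most of the random steps must be shown to have almost no effect on the count. An exact factorization, formula (14), makes this visible. In addition, we keep a bounded number of eigenvalues of $B$ off the real axis, so that the system never degenerates completely.

Section 2 describes the random polar derivatives. Section 3 treats the stability of (1). Section 4 analyses one step, and Section 5 proves the results above. The Appendix derives formula (3).

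We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$, with $C$ depending only on $\beta$ and $S$. The notation $X\asymp Y$ means $X\ll Y\ll X$.

## 2. Random polar derivatives

Our data are $n$ real *roots* $y_1,\dots,y_n$ and $n$ real *poles* $t_1,\dots,t_n$, with no pole equal to a root. Initially $n=N$, $y=a$ and $t_j=x-b_j$. The quantities $F$ and $R$ depend only on these data.

Let $\chi(z)=\prod(y_i-z)$. A *step* selects a pole $t$, draws fresh weights $w$ from the Dirichlet distribution with parameters $(k,\dots,k)$, and multiplies $\chi$ by
$$
r_w(z)=\sum_{i=1}^n w_i\frac{y_i-t}{y_i-z}.\tag{4}
$$
The pole $t$ is then discarded. The new polynomial is
$$
\mathsf p\prod_{i=1}^{n-1}(\hat y_i-z),\qquad \mathsf p=\sum_i w_iy_i-t .
$$
We call $\mathsf p$ the *pivot*.

For nonreal $z$, the fractions in (4) lie on a circle through $0$ and $1$. Hence $r_w(z)\notin(-\infty,0]$, and the new roots are real. Almost surely $\mathsf p\ne0$ and no remaining pole is a new root. Simple roots stay simple, because the new roots interlace the old ones in the coordinate $1/(z-t)$. We can therefore iterate until no pole is left.

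**Proposition 2.1.** *Let $\mathcal N$ be the number of negative pivots, and let $\Delta$ be the modulus of the product of all pivots. Then (3) holds, and it determines the law of $(\mathcal N,\Delta)$.*

This follows from two known identities for Jack polynomials, as explained in the Appendix. In particular, the law of $\mathcal N$ does not depend on the order of the poles. By backward induction, it is also unchanged if each pole is selected as a function of the past.

On $\mathbb C^+$, start with $L(z)=\sum\log(a_i-z)$ and add $\log r_w(z)$ at each step, always using principal branches. Letting $z\to i\infty$ shows that at every stage
$$
L(z)=\sum_i\log(y_i-z)-i\pi\nu+\text{a real constant},\tag{5}
$$
where $\nu$ is the number of negative pivots so far.

We will use two facts about the weights. For $c_i\in\mathbb C$, put $X=\sum(nw_i-1)c_i$. Then
$$
\mathbb EX^2=\frac{n\sum c_i^2-(\sum c_i)^2}{kn+1},\qquad 
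\mathbb E|X|^p\ll\Big(\sum|c_i|^2\Big)^{p/2}\quad(2\le p\le8).\tag{6}
$$
The first formula also holds with absolute values inside all the squares. For the second, write $nw_i=g_i/\bar g$, where the $g_i$ are independent Gamma$(k)$ variables and $\bar g$ is their average. Then $\bar g$ is independent of $w$, and $\bar gX$ is a sum of independent centered terms. The Marcinkiewicz–Zygmund inequality gives the bound.

## 3. Stability of the subordination system

### 3.1. Frames

In this section the poles may lie in the closed upper half-plane. For $\omega\in\mathbb C^+$ and $\omega'\in\mathbb C^-$, set
$$
\Lambda(\omega,\omega')=L(\omega)+\sum_j\log(t_j-\omega')-n\log(\omega-\omega').
$$
When $t_j=z-b_j$, the critical points of $\Lambda$ are the solutions of (1), with $\omega=\omega_1$ and $\omega'=z-\omega_2$.

A *frame* is a Möbius map $g$ of $\mathbb C^+$ onto the unit disc. In a frame, the letters $y_i,t_j,\omega$ denote images under $g$, and we put $p=1/g(\omega')$. Then
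$$
\Lambda=\mathcal L(\omega)+\sum_j\log(1-pt_j)-n\log(1-p\omega).
$$
Here $\mathcal L$ is the restriction of $\Lambda$ to $p=0$. It equals $\sum\log(y_i-\omega)$ up to a constant.

A step adds $\log r_w$ to $\mathcal L$, where $r_w$ is given by (4) in the disc coordinates. Indeed, with $\omega'=g^{-1}(\infty)$, the change of coordinates multiplies (4) by $(z-\omega')/(t-\omega')$. The principal branches agree, as one sees by letting $z\to t$.

Define maps $\mathsf S,\mathsf T$ by
$$
\sum_i\frac1{\omega-y_i}=-\frac{n\,\mathsf S(\omega)}{1-\omega\mathsf S(\omega)},\qquad
\sum_j\frac{t_j}{1-pt_j}=\frac{n\,\mathsf T(p)}{1-p\mathsf T(p)} .
$$
By convexity of discs, each is a holomorphic self-map of the unit disc or a unimodular constant. The critical points are given by $p=\mathsf S(\omega)$ and $\omega=\mathsf T(p)$. They therefore correspond to the fixed points of $\Phi=\mathsf S\circ\mathsf T$. At a critical point, put
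$$
R=n\,\frac{(1-|\omega|^2)(1-|p|^2)}{|1-p\omega|^2}\,|1-\Phi'(p)| .\tag{7}
$$

This does not depend on the frame. In half-plane coordinates, the fraction is $4\operatorname{Im}\omega\,|\operatorname{Im}\omega'|/|\omega-\omega'|^2$. The two maps have derivatives $1-(\omega-\omega')^2m_a'(\omega_1)$ and $1-(\omega-\omega')^2m_b'(\omega_2)$. So (7) agrees with (2).

By Schwarz's lemma, $R\le2n$. The critical point is unique unless $\Phi$ is the identity, and in that case $R=0$.

Given a frame, let $z$ now denote the mean of the poles, and assume $|z|<1$. Put
$$
\rho=1-|z|^2,\qquad V=n\rho,\qquad x_i=\frac{\rho}{z-y_i},\qquad d_j=t_j-z,
$$
$$
\varepsilon=\sum_i x_i,\qquad \alpha=\frac1V\sum_i x_i^2,\qquad \Sigma=\sum_j d_j^2,\qquad D=V-\alpha\Sigma-2z\varepsilon .
$$
Since $|x_i+\bar z|=1$, we have
$$
|x_i|^2+2\operatorname{Re}(zx_i)=\rho,\qquad |\alpha|\le1+2|\varepsilon|/V .\tag{8}
$$
Also $|\Sigma|\le\sum|d_j|^2\le V$, so that $|D|\le 2V+4|\varepsilon|$.

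The point $(\omega,p)=(z,0)$ is critical exactly when $\varepsilon=0$, and then $R=|D|$. Every critical point has this form in some frame.

**Lemma 3.1.** *There is an absolute constant $c_0>0$ with the following property. Move $j\ge0$ poles arbitrarily within the closed disc, and suppose that $D\neq 0$ and $|\varepsilon|+j\le c_0|D|$. Then the modified data have a unique critical point, and $R\asymp|D|$ there. If $j=0$, the critical value is $\mathcal L(z)+O(|\varepsilon|^2/|D|)$.*

*Proof.* Direct differentiation gives $\mathsf T(0)=z$, $\mathsf T'(0)=\Sigma/n$ and
$$
\mathsf S(z)=-\frac{\varepsilon}{V-z\varepsilon},\qquad \mathsf S'(z)=\frac\alpha\rho\,(1-z\mathsf S(z))^2-\mathsf S(z)^2 .
$$
Thus $V\Phi(0)=O(|\varepsilon|)$ and $V(1-\Phi'(0))=D+O(|\varepsilon|)$.

Write $\Phi=(\Phi(0)+p\Phi_1)/(1+\overline{\Phi(0)}p\Phi_1)$, where $|\Phi_1|\le1$. For $|p|\le1/2$, the Schwarz–Pick lemma gives
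$$
|\Phi_1(p)-\Phi_1(0)|\ll|p|(1-|\Phi_1(0)|)\le|p|\,|1-\Phi'(0)| .
$$
Therefore
$$
V(p-\Phi(p))=Dp+O(|\varepsilon|+|D||p|^2).\tag{9}
$$

For such $p$ we have $1-|\mathsf T(p)|\asymp\rho$ and $|\mathsf T'(p)|\ll\rho$, and $|\mathsf S'|\ll1/\rho$ near $\mathsf T(p)$. Moving $j$ poles changes $\mathsf T$ by $O(j/n)$. Hence it adds $O(j)$ to (9).

Rouché's theorem now gives a fixed point with $|p|\ll(|\varepsilon|+j)/|D|$. By Cauchy's estimate, $V(1-\Phi')=D(1+O(c_0))$ there. So (7) yields $R\asymp|D|$.

For $j=0$, integrate $d\Lambda$ along the curve $(\mathsf T(p),p)$. On this curve $\partial_p\Lambda=0$ and $\partial_\omega\Lambda\ll n|p-\Phi(p)|\ll|\varepsilon|/\rho$. The path of $\omega$ has length $O(\rho|\varepsilon|/|D|)$. ∎

### 3.2. Reserved poles

Call real data *generic* if their $2n$ entries are distinct. Let $c>0$ be small and let $M$ be a large integer. Both will be chosen in Section 5, and until then implicit constants do not depend on them.

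Take generic data with $n\ge M$, choose a frame, and replace $t_1,\dots,t_M$ by the center of the disc. We call the result a *state*. The quantities $z,V,\varepsilon,\alpha,\Sigma,D$ and $\mathcal L$ are computed after this replacement. The quantities $F$ and $R$ still refer to the real data. In a state,
$$
V=M+\sum_j|d_j|^2 .
$$

Put
$$
\varphi=\frac{|\varepsilon|^2}{\sqrt{M|D|}},
$$
and call the state *admissible* if $\varphi\le4c^2M$. By (8), $\operatorname{Re}D\ge M-4|\varepsilon|$. For small $c$, every admissible state therefore satisfies
$$
M/2\le|D|\le3V,\qquad|\varepsilon|\le4c|D|,\qquad|\arg D|\le 2\pi/3,\qquad|\alpha|\le2 .\tag{10}
$$

**Lemma 3.2.** *Generic data with $n>M$ have a state with $\varepsilon=0$.*

*Proof.* Compose one fixed frame with the maps $\zeta\mapsto(\zeta-o)/(1-\bar o\zeta)$, where $|o|<1$. As $|o|\to1$, all the roots and unreserved poles, with at most one exception, come arbitrarily close to $-o$. For $|o|$ near $1$ we thus have $z+o=Mo/n+O(1/n)$. Also $|z|\le1-M/n$, so an exceptional root contributes at most $n/M$ to the following sum:
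$$
o\sum_i\frac1{z-y_i}=\frac{n^2}{M}\big(1+O(1/M)\big).
$$
The continuous function $o\mapsto\varepsilon$ has winding number $-1$ near the unit circle, so it has a zero. ∎

**Lemma 3.3.** *In an admissible state,*
$$
\operatorname{Im}\mathcal L(z)=-\pi(\nu+nF)+O(M),\qquad \log|D|=\log(1+R)+O(M).
$$

*Proof.* By Lemma 3.1 with $j=0$, the state has a critical point. Its value is $\mathcal L(z)+O(M)$, and the quantity (7) there is comparable to $|D|$.

If $|D|\ge2M/c_0$, apply Lemma 3.1 while moving the $M$ reserved poles back. This gives $R\asymp|D|$. If $R\ge M/c_0$, apply the lemma in the other direction, starting from a frame centered at the critical point of the real data. Uniqueness again gives $R\asymp|D|$. In the remaining case, both $|D|$ and $1+R$ lie between $1$ and $O(M)$. This proves the second claim.

For the first claim, suppose for the moment that all poles lie in $\mathbb C^+$. Then $\Phi$ has relatively compact range. So there is a unique critical point, and its value $\Lambda_*$ is holomorphic in the poles.

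We have $\partial\Lambda_*/\partial t_j=1/(t_j-\omega')$, and $-\omega'$ is a Pick function of $t_j$. By Nevanlinna's representation, this derivative equals $\int(t_j-y)^{-1}\mu(dy)$ for a positive measure $\mu$ of mass at most $1$. Moving one pole therefore changes $\operatorname{Im}\Lambda_*$ by at most $\pi$.

Now shift all the real poles by $i\eta$. Then
$$
\operatorname{Im}\Lambda_*=-\pi\nu+n\int\arg(y-i\eta)\,(\mu_y\boxplus\mu_{-t})(dy).
$$
Indeed, the $\eta$-derivatives of the two sides agree by (1), and their limits at infinity agree by (5). The atoms of a free convolution lie at sums of atoms [6], so there is none at $0$. Hence the right side tends to $-\pi(\nu+nF)$ as $\eta\downarrow0$.

Move the $M$ reserved poles to the center of the frame, at a cost of at most $\pi M$. Then let $\eta\downarrow0$. By the implicit function theorem, $\Lambda_*$ converges to the critical value of the state. ∎

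## 4. Approximate subordination in one step

We keep the frame fixed and perform a step with an unreserved pole $t$. Hats denote the quantities of the new state. Put
$$
d=t-z,\qquad u=\frac{|d|^2}V,\qquad \delta=\sqrt{\frac{|D|}V},\qquad h=u\delta,\qquad q=\frac{|d|^2-\alpha d^2}{V}.
$$
Let $I=\operatorname{Im}(\hat{\mathcal L}(\hat z)-\mathcal L(z))$. For $|\sigma|\le S$, put $\psi=\log\mathbb Ee^{\sigma I}$. Let $\mathbb Q$ be the law of the step with density $e^{\sigma I-\psi}$.

**Proposition 4.1.** *In an admissible state with $n>M$, the pole can be selected so that $q=O(h)$ and the following hold.*

*(i) The increments $\hat\varepsilon-\varepsilon$ and $\hat D-D$ are $O(1)$, and their $\mathbb Q$-variances are $O(u\delta^2)$.*

*(ii) We have*
$$
\mathbb E_{\mathbb Q}\hat\varepsilon=\varepsilon(1-q)+O\big(h+h|\varepsilon|^2/|D|\big),\qquad 
\mathbb E_{\mathbb Q}\hat D=D(1-q)+O(h+h|\varepsilon|).
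$$

*(iii) We have*
$$
\psi=\frac{\sigma^2}{4k}\operatorname{Re}q-\frac\sigma2\Big(1-\frac1k\Big)\operatorname{Im}q+O\Big(|\sigma|\,u\big(V^{-1/2}+|\varepsilon|^2/V\big)\Big).
$$

The factors of $\delta$ in (i) and (ii) are what make the final estimate uniform.

*Proof.* We repeatedly use
$$
\rho\le2|d|\le4,\qquad 1/n=\rho/V,\qquad (1+|\varepsilon|)/V\ll\delta^2\ll1 .
$$

**Selection of the pole.** Put
$$
\kappa=-\alpha z-\bar z,\qquad \gamma_i=(x_i-\alpha\bar x_i)(x_i+\bar z),\qquad\theta_j=\bar d_j-\alpha d_j .
$$
From (8), and from $|t_j|=1$ for $j>M$, we obtain
$$
x_i^2=\kappa x_i+\alpha\rho+\gamma_i,\qquad \rho+\kappa d_j-\alpha d_j^2=\theta_jt_j\quad(j>M).\tag{11}
$$
Expanding the squares gives
$$
\sum_i|\gamma_i|^2=V(1-|\alpha|^2)+O(|\varepsilon|),\qquad \sum_j|\theta_j|^2=(1+|\alpha|^2)(V-M)-2\operatorname{Re}(\alpha\Sigma).
$$
The total of these two sums is at most $2\operatorname{Re}D+O(|\varepsilon|)$. So each is $O(V\delta^2)$.

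If $V\ge4M$, then $\sum_{j>M}|d_j|^2\ge V/2$. Some unreserved pole therefore satisfies
$$
|\theta|\ll|d|\delta .\tag{12}
$$
If $V<4M$, then $\delta\asymp1$ and every pole satisfies (12). Select such a pole. Since $q=d\theta/V$, we have $q=O(h)$.

**An exact factorization.** Use the coordinate $v$ given by $\omega=z+\rho v$, with $|v|$ at most a small constant. Put
$$
H_w(v)=\sum_i\frac{nw_ix_i}{1+vx_i},\qquad \Gamma_w(v)=\sum_i\frac{nw_i\gamma_i}{1+vx_i},\qquad\varepsilon_w=H_w(0).
$$
We omit the subscript $w$ when all weights equal $1/n$. Then $r_w=1+(d-\rho v)H_w/V$, and
$$
\ell(v):=\hat{\mathcal L}(z+\rho v)-\mathcal L(z)=\sum_i\log(1+vx_i)+\log r_w .
$$

Set $W=V-\rho$. The point $\hat z$ corresponds to $v_0=-d/W$, and
$$
\hat V=V-\frac VW|d|^2,\quad \hat\Sigma=\Sigma-\frac VWd^2,\quad
\hat\varepsilon=\frac{\hat V}W\ell'(v_0),\quad\hat\alpha=-\frac{\hat V}{W^2}\ell''(v_0).\tag{13}
$$

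Let $Q(v)=1+\kappa v-\alpha\rho v^2$ and $\lambda=\kappa-\alpha d$. The first identity in (11) gives
$$
QH_w=\varepsilon_w-\alpha Vv-v\Gamma_w .
$$
The second says that $\rho+d\lambda=\theta t$. Substituting both into $r_w$, we find
$$
r_w=\frac{1+\lambda v}{Q}\Big(1+\frac{d\varepsilon_w}V\Big)(1-vE_w),\qquad 
E_w=\frac{\theta t\,\varepsilon_w+(d-\rho v)\Gamma_w}{(V+d\varepsilon_w)(1+\lambda v)}.\tag{14}
$$
The middle factor does not depend on $v$. Thus the weights affect $\hat\varepsilon$ and $\hat\alpha$ only through $E_w$.

**Equal weights.** Since $\sum\gamma_i=-\kappa\varepsilon$, we can write $\Gamma=-\kappa\varepsilon-vK(v)$, where
$$
K(v)=\sum_i\frac{\gamma_ix_i}{1+vx_i}=O(V\delta).
$$
In particular $E=O(|d|\delta)$. Split $\ell'=\ell_1+\ell_2$, with
$$
\ell_1=-\frac{\alpha Vv}Q+\Big(\log\frac{1+\lambda v}Q\Big)',\qquad
\ell_2=\varepsilon+\frac{(\alpha\rho\varepsilon+K)v^2}{Q}+\big(\log(1-vE)\big)' .
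$$
All remainders below are holomorphic in $v$, so they may be differentiated.

Put $P=(1+\lambda v)(1+\alpha dv)$. Then $Q=P-\alpha\theta tv^2$, and
$$
\ell_1=-\alpha\,\frac{W(v-v_0)+\theta tv}{P}+2\alpha\theta tv+O\big(|\theta||v|^2+V|\theta||v|^3\big).
$$
Hence $\ell_1(v_0)=O(h)$. Using $W^2P(v_0)=(V-\theta t)(W-|d|^2+d\theta)$, we also get
$$
\begin{aligned}
-\frac{\hat V}{W^2}\ell_1'(v_0)
&=\alpha\,\frac{1+\theta t/W}{(1-\theta t/V)\big(1+d\theta/(W-|d|^2)\big)}-\frac{2\alpha\theta t}{V}+O(h/V)\\
&=\alpha(1-q)+O(h/V).
\end{aligned}
$$

Next, (11) and (14) give
$$
E(0)=\frac{(\rho-\alpha d^2)\varepsilon}{V+d\varepsilon},\qquad 
E'(0)=\frac{-dK(0)+\alpha d\theta t\varepsilon}{V+d\varepsilon}=-\frac{dK(0)}V+O(h|\varepsilon|).
$$
Moreover,
$$
\log(1-vE)=-E(0)v-\big(E'(0)+\tfrac12E(0)^2\big)v^2+O(|d|\delta|v|^3).
$$
In $\ell_2'(v_0)$, the two terms containing $K(0)$ add up to $2K(0)(v_0+d/V)=O(h)$. Therefore
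$$
\ell_2(v_0)=\varepsilon\Big(1-\frac{\rho-\alpha d^2}V\Big)+O\Big(h+\frac{u|\varepsilon|^2}V\Big),\qquad
\ell_2'(v_0)=-\frac{2\alpha\varepsilon d}n+O(h+h|\varepsilon|).
$$

Since $\hat V/W=1+(\rho-|d|^2)/V+O(u/V)$, formula (13) yields
$$
\hat\varepsilon=\varepsilon(1-q)+O\Big(h+\frac{h|\varepsilon|^2}{|D|}\Big),\qquad
\hat\alpha=\alpha(1-q)+\frac{2\alpha\varepsilon d}{nV}+O\Big(\frac{h+h|\varepsilon|}V\Big).
$$
Now use $\alpha\Sigma/V=1+O(\delta^2)$ and $\hat z=z-d/(n-1)$. Up to errors $O(h+h|\varepsilon|)$,
$$
\hat V-\hat\alpha\hat\Sigma=(V-\alpha\Sigma)(1-q)-\frac{2\varepsilon d}n,\qquad 
2\hat z\hat\varepsilon=2z\varepsilon(1-q)-\frac{2\varepsilon d}n .
$$
The last terms cancel in $\hat D$; this is why $D$ contains $-2z\varepsilon$. We have proved the formulas in (ii) for equal weights. The increments are then $O(1)$, because $Vh\ll1$.

Finally, $r(v_0)=1-v_0H(v_0)$. Taylor's formula gives
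$$
\ell(v_0)=\frac{\alpha d^2}{2V}+O\big(u(1+|\varepsilon|^2)/V\big).\tag{15}
$$

**Random weights.** Put
$$
X=\frac{d(\varepsilon_w-\varepsilon)}V,\qquad 
Y(v)=\frac{\theta t(\varepsilon_w-\varepsilon)+(d-\rho v)(\Gamma_w-\Gamma)}{V\delta},\qquad Z=|X|+\sup_v|Y(v)| .
$$
Both $X$ and $Y$ are linear in the centered weights. By (6), (12) and Cauchy's formula on a slightly larger disc, $\mathbb EZ^p\ll u^{p/2}$ for $2\le p\le8$.

Suppose first that $Z$ is small. Since $E=O(\delta)$, formula (14) shows that $\log(1-vE_w)-\log(1-vE)$ is a centered linear term of size $O(\delta Z)$, plus $O(\delta Z^2)$.

For arbitrary weights, $|\operatorname{Im}\log r_w|\le\pi$ on $|v|<1/2$. So the first two derivatives of $\log r_w$ at $v_0$ are bounded.

It follows that $\hat\varepsilon$, $V\hat\alpha$ and $\hat D$ differ from their values at equal weights by $O(1)$. Each difference is also a centered linear term of size $O(\delta Z)$, plus $O(\delta Z^2+Z^4)$.

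In the same way, $I$ differs from its value at equal weights by a bounded variable of the form
$$
\operatorname{Im}\big(X-\tfrac12X^2\big)+\big(\text{a centered linear term of size }O(\eta Z)\big)+O(\eta Z^2+Z^3),\tag{16}
$$
where $\eta=(1+|\varepsilon|)/V$. Hence the density of $\mathbb Q$ is bounded and equals $1+O(Z+\sqrt u)$. Since $u^2\ll u\delta^2$, statements (i) and (ii) follow.

By (6) and (8),
$$
\mathbb EX^2=\frac{\alpha d^2}{kV}+O(u\eta),\qquad\mathbb E|X|^2=\frac uk+O(u\eta).
$$
Thus $\mathbb E(\operatorname{Im}X)^2=\operatorname{Re}q/(2k)+O(u\eta)$. Expand $\psi$ using (15) and (16), and note that $\operatorname{Im}(\alpha d^2)/V=-\operatorname{Im}q$. This gives (iii). ∎

## 5. Fluctuations and the local law

*Proof of Theorem 1.1.* Put $\sigma=-s/\pi$ and $\chi_s=\sigma^2/(4k)=s^2/(2\pi^2\beta)$. For data of size $n$, define
$$
\mathcal K=(1+R)^{-\chi_s}\,\mathbb E\,e^{s(\mathcal N-nF)} .
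$$
We must show that $|\log\mathcal K|\ll|s|$.

**Reduction to generic data.** For fixed weights, the pivots are continuous in the data, and almost surely they are nonzero. So the law of $\mathcal N$ is continuous in the data. The same is true of $F$, because free convolution is weakly continuous and has no atom at the level considered.

The function $R$ is continuous where it is positive, by the implicit function theorem. Suppose now that $R$ stays bounded below along a convergent sequence of data. By (7), the hyperbolic distance between $\omega$ and $\overline{\omega'}$ stays bounded.

Suppose these two points approached the boundary. Their common limit could not be both a root and a pole. In the frame with $p=0$, either all the roots or all the poles would then tend to a single point. The first alternative contradicts $\varepsilon=0$, and the second contradicts the lower bound on $\rho$. Hence the critical points have a limit point away from the boundary, and $R$ is continuous everywhere. We may thus assume that the data are generic.

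**Running the steps.** If $n\le M$, then $\mathcal K=e^{O(|s|M)}$. Otherwise, start from the state given by Lemma 3.2. Perform steps as in Proposition 4.1, and let $\mathbb Q$ be the law in which every step is tilted.

Stop at the first time $\tau$ at which $n=M$ or $\varphi>c^2M$. Let $\mathcal E$ be the event that we stop with $n>M$.

In each step $u\le(V-\hat V)/V$, and always $V\ge M$. With $\varpi=h(M/|D|)^{1/4}$, we obtain the deterministic bound
$$
\sum\varpi\ll\sum u\,(M/V)^{1/4}\ll1,\tag{17}
$$
where the sums run over the steps before $\tau$. Before that time,
$$
|\varepsilon|\le cM^{3/4}|D|^{1/4}.\tag{18}
$$

We expand $\hat\varphi$ and $\log\hat D$ about the point $(\varepsilon(1-q),D(1-q))$. By Proposition 4.1 and (18), the displacement from this point is bounded, and its second moment is $O(hM)$. On the relevant region, the first derivatives of $\varphi$ are $O((M/|D|)^{1/4})$ and the second derivatives are $O((M|D|)^{-1/2})$.

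By (8), $\operatorname{Re}q\ge-2u|\varepsilon|/V$. Consequently
$$
|1-q|^{3/2}\le1+Ch(1+|\varepsilon|)/|D| .
$$
Proposition 4.1(ii) now gives, conditionally on the past,
$$
\mathbb E_{\mathbb Q}(\hat\varphi-\varphi)\le C\varpi+C\varphi\, h\frac{1+|\varepsilon|}{|D|}\le C'\varpi(1+c^3M),
$$
and
$$
\mathbb E_{\mathbb Q}(\log\hat D-\log D)=-q+O(\varpi).
$$
Both increments are bounded, and their conditional variances are $O(\varpi)$. In particular, for large $M$ the state at time $\tau$ is still admissible.

A martingale with bounded increments and bounded total conditional variance has bounded exponential moments of every fixed order. By (17), this applies to the martingale parts of $\varphi$ and of $\log D$, uniformly in $M$.

Fix $c$ so small that the total drift of $\varphi$ is at most $c^2M/2+O(1)$. Then, for every $A_0>0$,
$$
\mathbb Q(\mathcal E)\le C(A_0)\,e^{-A_0M}.\tag{19}
$$
If $\mathcal M$ denotes the martingale part of $\log D$ at time $\tau$, then also
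$$
\sum q=\log D_0-\log D_\tau+\mathcal M+O(1).
$$

By (10), the imaginary parts of these logarithms are bounded. By (17) and (18), the errors in Proposition 4.1(iii) sum to $O(|s|M)$. Therefore
$$
\sum\psi=\chi_s\log\frac{|D_0|}{|D_\tau|}+O\big(|s|(M+|\mathcal M|)\big).\tag{20}
$$

**Closing the estimate.** Given the past at time $\tau$, the variable $\mathcal N-\nu$ has the law of the count for the remaining real data. Let $\mathcal K_\tau$ be the value of $\mathcal K$ for those data. Apply Lemma 3.3 at times $0$ and $\tau$, and use (20). This gives
$$
\mathcal K=\mathbb E_{\mathbb Q}\Big[e^{O(|s|(M+|\mathcal M|))}\big(\mathbf 1_{\mathcal E^c}+\mathcal K_\tau\mathbf 1_{\mathcal E}\big)\Big].\tag{21}
$$

The exponential in (21) lies between $\Xi^{-1}$ and $\Xi$, where $\Xi=e^{C|s|(M+|\mathcal M|)}$. By the Cauchy–Schwarz inequality, $\mathbb E_{\mathbb Q}[\Xi;\mathcal E]\le e^{C'M}\mathbb Q(\mathcal E)^{1/2}$. Choose $A_0>2C'$ in (19), and then fix $M$ so large that this bound is at most $1/2$. From now on, constants may depend on $M$. In particular $\mathbb E_{\mathbb Q}\Xi^{\pm1}=1+O(|s|)$.

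Let $\mathcal K^+$ be the supremum of $\max(\mathcal K,1)$ over generic data of size at most $N$. Let $\mathcal K^-$ be the infimum of $\min(\mathcal K,1)$ over the same set. The supremum is finite, since $\mathcal K\le e^{|s|N}$. From (21),
$$
\mathcal K^+-1\le C|s|+\tfrac12(\mathcal K^+-1),\qquad 1-\mathcal K^-\le C|s|+\tfrac12(1-\mathcal K^-).
$$
Thus $\mathcal K=1+O(|s|)$. In addition $\mathcal K\ge\mathbb E_{\mathbb Q}[\Xi^{-1};\mathcal E^c]$, which is bounded below. Hence $|\log\mathcal K|\ll|s|$. ∎

*Proof of Corollary 1.2.* For (i), divide the inequality of the theorem by $|s|$ and let $s\to0$. For (ii), take $s=\pi\sqrt\beta\,\xi/\sqrt{\log R}$ with $\xi\in\mathbb R$ fixed. The moment generating function of the normalized variable then tends to $e^{\xi^2/2}$. Part (iii) is immediate. ∎

*Proof of Corollary 1.3.* Take $s=\pm\pi\sqrt{2\beta}$, so that $\chi_s=1$. Since $R\le2N$, Markov's inequality gives
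$$
\mathbb P\{|\mathcal N(x)-NF(x)|>y\}\le CNe^{-\pi\sqrt{2\beta}\,y}.
$$
By Fatou's lemma, the same bound holds for both one-sided limits at any $x$.

Apply it to these limits at the quantiles $\inf\{x:F(x)\ge i/N\}$, for $1\le i\le N$. By monotonicity, the supremum over $x$ exceeds the largest of these $2N$ deviations by at most $1$. A union bound finishes the proof. ∎

## Appendix: A derivation of formula (3)

Let $C_\lambda$ be the Jack polynomials of index $1/k$, normalized so that $\sum_{|\lambda|=j}C_\lambda(x)=(\sum x_i)^j$. Put $[r]_\lambda=\prod_i(r-k(i-1))_{\lambda_i}$. Then
$$
J(b,\xi)=\sum_\lambda\frac{C_\lambda(b)C_\lambda(\xi)}{|\lambda|!\,C_\lambda(1^N)} .
$$
Let $\mathfrak D$ be the tuple of Dunkl operators. The definition of the $\beta$-sum says that $\mathbb Ef(c)=[J(b,\mathfrak D)f](a)$. This functional is unchanged if a constant is added to all $a_i$ and subtracted from all $b_j$.

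We use two known identities. The first is due to Brennecken and Rösler [10, Theorem 3.3]:
$$
C_\lambda(\mathfrak D)\prod_i x_i^r=(-1)^{|\lambda|}[-r]_\lambda\,C_\lambda(1/x)\prod_i x_i^r .\tag{22}
$$
The second is the integral formula of Okounkov and Olshanski [22], combined with the Dixon–Anderson lemma [1]. Let $\hat x$ be the $n-1$ roots of $\sum_i w_i\prod_{j\ne i}(x_j-z)$. If $\lambda$ has at most $n-1$ parts, then
$$
\frac{C_\lambda(x)}{C_\lambda(1^n)}=\mathbb E\,\frac{C_\lambda(\hat x)}{C_\lambda(1^{n-1})}.\tag{23}
$$

*Proof of Proposition 2.1.* Suppose first that the poles lie in an interval $\mathcal I$, and that $\min y_i-\max\mathcal I>|\mathcal I|$. For $t_0\in\mathcal I$, put
$$
\Psi_n(y;t)=\prod_i(y_i-t_0)^r\sum_\lambda[-r]_\lambda\frac{C_\lambda\big(1/(y-t_0)\big)\,C_\lambda(t-t_0)}{|\lambda|!\,C_\lambda(1^n)} .
$$
The series converges. Indeed, $C_\lambda$ has nonnegative coefficients, $|[-r]_\lambda|\le[r+2kn]_\lambda$, and $\sum_\lambda[r]_\lambda C_\lambda(x)/|\lambda|!=\prod(1-x_i)^{-r}$ (see [24, 15]).

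Take $y=a$ and $t=z-b$ with $z$ large and negative, and let $\mathcal I$ and $t_0$ move with $z$. By (22), the expansion of $\Psi_N$ in $1/z$ is that of $\mathbb E\prod(c_i-z)^r$. By analyticity in $z$, it follows that $\Psi_n$ does not depend on $t_0$.

Choose $t_0=t_n$. Then only partitions with at most $n-1$ parts contribute, and (23) applies with $x_i=1/(y_i-t_n)$. Its roots are $\hat x_i=1/(\hat y_i-t_n)$, where $\hat y$ comes from a step with pole $t_n$. Since $r_w(t_n)=1$, we have $\prod(y_i-t_n)=\mathsf p\prod(\hat y_i-t_n)$. Therefore
$$
\Psi_n(y;t)=\mathbb E\big[\mathsf p^r\,\Psi_{n-1}(\hat y;t_1,\dots,t_{n-1})\big].
$$
The new roots lie between the extreme old roots, so we can iterate. For large negative $z$ we obtain
$$
\mathbb E\prod_i(c_i-z)^r=\mathbb E\prod_j\mathsf p_j^{\,r}.\tag{24}
$$

Now run the same steps with $z\in\mathbb C^+$. Suppose that a horizontal line separates the roots, which lie below it, from the poles. At a point above the line, the fractions in (4) lie in a disc that omits $0$. So the new roots stay below the line, and the pivot lies in $\mathbb C^-$.

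By induction on $n$, the right side of (24) is then holomorphic in the data and symmetric in the roots. Here we use that a symmetric holomorphic function of the new roots is holomorphic in the coefficients of the new polynomial.

The product of the pivots is locally bounded in $z$, uniformly in the weights. This is because $\chi r_w$ is a convex combination of polynomials whose Mahler measure is at most $1+|t|$ times that of $\chi$. As $z\to x\notin\{a_i+b_j\}$, the pivots converge almost surely to the real ones.

By dominated convergence, the right side of (24) has boundary value $\mathbb E[\Delta^re^{-i\pi r\mathcal N}]$ at $x$. It agrees with the left side on a half-line, so it is the analytic continuation of the left side. This proves (3).

For uniqueness, subtract two laws satisfying (3), and rescale so that $\Delta\le1$. We obtain $\sum_je^{-i\pi rj}f_j(r)=0$, a finite sum in which the Mellin transforms $f_j$ are bounded and holomorphic on $\operatorname{Re}r>0$. Suppose that $j$ is the largest index with $f_j\not\equiv0$. Then $f_j(1+i\xi)=O(e^{-\pi\xi})$ as $\xi\to+\infty$. This is impossible, since the logarithmic integral of a nonzero bounded holomorphic function converges. ∎
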